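# The geometric Gross–Prasad conjecture for special orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben-Zvi, Sakellaridis and Venkatesh conjecture that the Langlands transform of the Gross–Prasad period sheaf is an irreducible Clifford module over an explicit open substack $\mathrm{Loc}^\circ$ of local systems. Chen and Wang proved this for $\mathrm{SO}_n\times \mathrm{SO}_{n-1}$ over the irreducible local systems in the neutral component. We prove it over all of $\mathrm{Loc}^\circ$, including the second component and the reducible locus, and show that this open substack cannot be enlarged. We also prove the Clifford module statement for the Bessel periods of $\mathrm{SO}_n\times\mathrm{SO}_m$ in every odd corank $n-m$.

## 1. Introduction

### 1.1. The conjecture

Let $C$ be a smooth projective connected complex curve of genus $g\ge2$. Let $\Omega$ be its canonical bundle, and fix a square root of $\Omega$. For a reductive group $G$, let
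$$\mathbb L_G:\mathrm{Dmod}(\mathrm{Bun}_G)\xrightarrow{\sim}\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc}_{\check G})$$
be the de Rham Langlands equivalence [GLC]. We embed $\mathrm{QCoh}$ in $\mathrm{IndCoh}$ by tensoring with the dualizing complex, so that $!$-pullback restricts to the usual pullback. A *graded line bundle* is a line bundle with a constant cohomological shift.

Let $n=m+2k+1$ with $k\ge0$, and put $G_{n,m}=\mathrm{SO}_n\times\mathrm{SO}_m$. Let $\mathcal B_{n,m}$ classify:

- an $\mathrm{SO}_n$-bundle $\mathcal V$ and an $\mathrm{SO}_m$-bundle $\mathcal W_0$;
- isotropic subbundles $0=\mathcal E_0\subset\dots\subset\mathcal E_k\subset\mathcal V$, with isomorphisms $\mathcal E_i/\mathcal E_{i-1}\cong\Omega^{k+1-i}$;
- an isomorphism of $\mathrm{SO}_{m+1}$-bundles $\mathcal E_k^\perp/\mathcal E_k\cong\mathcal W_0\oplus\mathcal O$.

Let $\mathcal E_{k+1}\subset\mathcal E_k^\perp$ be the preimage of $\mathcal O$. For $1\le i\le k$, the extension $\mathcal E_{i+1}/\mathcal E_{i-1}$ has a class $e_i\in H^1(C,\Omega)=\mathbb C$. The *Bessel period sheaf* and its transform are
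$$P_{n,m}=(\mathcal B_{n,m}\to\mathrm{Bun}_{G_{n,m}})_!\exp(e_1+\dots+e_k),\qquad \mathcal F_{n,m}=\mathbb L_{G_{n,m}}P_{n,m}.$$
For $m=n-1$, the sheaf $P_{n,m}$ is the $!$-pushforward of the constant sheaf on $\mathrm{Bun}_{\mathrm{SO}_{n-1}}$. For $m\le1$, it is the Whittaker sheaf.

Let $\check M$ be the tensor product of the standard representations of the two factors of $\check G_{n,m}$. It is symplectic. Put $E=R\Gamma_{\mathrm{dR}}(C,\check M)[1]$, a perfect complex on $\mathrm{Loc}_{\check G_{n,m}}$ whose fibre at $\sigma$ has $H^i(C,\check M_\sigma)$ in degree $i-1$.

Let $\mathrm{Loc}^\circ$ be the open substack where $H^0(C,\check M_\sigma)=0$. There $E$ is a vector bundle of rank $(2g-2)\dim\check M$ with a nondegenerate symmetric form. Conjecture 12.8.1 of [BZSV] predicts an isomorphism of algebras in $\mathrm{QCoh}(\mathrm{Loc}^\circ)$:
$$\mathrm{Cl}(E)\cong\underline{\mathrm{End}}(\mathcal F_{n,m}|_{\mathrm{Loc}^\circ}).\tag{1.1}$$

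### 1.2. Previous results

For $m\le1$, (1.1) is the Whittaker normalization of $\mathbb L$. For $n\le3$ it follows from Feng–Wang [FW], as noted in [CW]. Liu and Wang [LW] constructed Clifford actions on geometric periods. They proved irreducibility for periods of Hecke eigensheaves of $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$.

To our knowledge, the best result for $n\ge4$ is due to Chen and Wang [CW]. They prove (1.1) for $m=n-1$ over the neutral component of the locus of irreducible local systems. They remark that their method should also reach the other component of that locus.

### 1.3. The new result

**Theorem.** *Let $n\ge4$ and $2\le m<n$, with $n-m$ odd.*

1. *Up to a cohomological shift, $\mathcal F_{n,m}|_{\mathrm{Loc}^\circ}$ is a vector bundle of rank $2^{(g-1)\dim\check M}$. There is an isomorphism (1.1) over all of $\mathrm{Loc}^\circ$.*
2. *For $m=n-1$, this isomorphism is the canonical action map of [LW, CW]. Thus the conjecture stated in [CW, §1.1] holds in full for $g\ge2$.*
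3. *For $m=n-1$, $\mathrm{Loc}^\circ$ is the largest open substack on which $\mathcal F_{n,m}$ is perfect.*

For $m<n-1$, we construct the isomorphism from the one in (2) by taking a constant term. We do not compare it with an action arising from local relative duality.

The proof has three steps. A Harder–Narasimhan estimate gives finiteness at reducible local systems (§3). Local freeness then follows by extending the Atiyah class argument of Chen and Wang to the singular locus (§4). Finally, we read off the rank at a *reducible* local system from one coefficient of a constant term (§§5–7).

From [CW] we use the two identities recalled in (I5) below. We do not use their main theorem or their computations with opers and the Hitchin fibration. Section 5 is a geometric form of classical Rankin–Selberg unfolding; compare [GPR, Ly]. Reducing Bessel periods to corank one by parabolic induction is an idea from the classical theory [GGP, BPC].

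## 2. Results used

Let $\Psi:\mathrm{IndCoh}\to\mathrm{QCoh}$ be the canonical functor. It is t-exact and is an equivalence on bounded below objects.

**(I1)** For semisimple $\check G$, the stack $\mathrm{Loc}_{\check G}$ is a classical, reduced, local complete intersection. Its connected components are irreducible and are indexed by $\pi_1(\check G)$. See [BD, §2.11], and also [Li].

**(I2)** The equivalence $\mathbb L$ is compatible with products of groups and with Hecke functors. It sends the Whittaker sheaf to a graded line bundle [GLC].

Consequently, translation of $\mathrm{Bun}_G$ by $z(\mathcal L)$, for a central cocharacter $z$ and a line bundle $\mathcal L$ on $C$, corresponds to tensoring with a line bundle. Also, D-modules on the degree $d$ component of $\mathrm{Bun}_{\mathrm{GL}_k}$ correspond to objects of central weight $\pm d$, with a fixed sign.

**(I3)** The functor $\Psi\mathbb L_G$ has bounded cohomological amplitude [GLC, I, Proposition 1.8.2 and Theorem 2.1.2].

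**(I4)** Let $Q\subset G$ be a parabolic with Levi $L$, and let $p:\mathrm{Bun}_Q\to\mathrm{Bun}_G$ and $q:\mathrm{Bun}_Q\to\mathrm{Bun}_L$ be the usual maps. Let $\check p,\check q$ be their analogues for local systems. The map $\check p$ is proper, and $\check q$ has finite Tor dimension. Put $\mathrm{Eis}_Q=p_!q^*[\dim q]$, where $\dim q$ is the relative dimension. By [GLC, III, Theorem 14.2.2],
$$\mathbb L_G\,\mathrm{Eis}_Q(K)\cong\check p_*\check q^*(\ell\otimes\mathbb L_LK).\tag{2.1}$$
Here the graded line bundle $\ell$ encodes a constant shift and the translation by $\rho_Q(\Omega)$. Thus the connected centre of $\check L$ acts on $\ell$ by $(\det\check{\mathfrak n})^{\varepsilon(g-1)}$, where $\check{\mathfrak n}$ is the nilradical of the dual parabolic. The sign $\varepsilon$ is independent of $G$ and $Q$.

For holonomic $K$, let $\mathrm{CT}_Q(K)$ be $q_!p^*K$, suitably shifted on each component. Passing to right adjoints in (2.1) and using [DG3, Theorem 1.2.3] gives
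$$\ell\otimes\mathbb L_L\,\mathrm{CT}_Q(K)\cong\check q_*\check p^!\,\mathbb L_GK.\tag{2.2}$$
In (2.2), $\ell,\check p,\check q$ are attached to the opposite parabolic.

**Atiyah classes.** An ind-coherent sheaf $\mathcal K$ on a quasi-smooth stack has an Atiyah class $\mathrm{At}(\mathcal K):T[-1]\otimes\mathcal K\to\mathcal K$, where $T$ is the tangent complex. We use the following standard properties; see [GR, Chapter 8] and [CW, §2.2].

- It is natural in $\mathcal K$, and $\mathrm{At}(f^!\mathcal K)=f^!\mathrm{At}(\mathcal K)\circ(df\otimes\mathrm{id})$.
- On $B\mathbb G_m$ it is the action of the Lie algebra.
- On an affine scheme it induces the operators $H^1(T)\to\mathrm{Hom}(\mathcal K,\mathcal K[2])$ that define singular support. If these vanish, then $\mathcal K\in\mathrm{QCoh}$ by [AG, Theorem 4.2.6].

From now on,
$$G=G_{n,n-1},\qquad H=\mathrm{SO}_{n-1},\qquad P=P_{n,n-1},\qquad\mathcal F=\mathbb L_GP.$$

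**(I5)** By [CW, §§2.5.2–2.5.3], which rests on [BFT, LW], there is a map $c:E\otimes\mathcal F\to\mathcal F$ on all of $\mathrm{Loc}_{\check G}$ satisfying the following identities. Write $c^2:E\otimes E\otimes\mathcal F\to\mathcal F$ for its iterate, and $\mathrm{sw}$ for the swap of $E\otimes E$ with the Koszul sign. Then
$$c^2\circ(1+\mathrm{sw})=\kappa\langle\ ,\ \rangle\otimes\mathrm{id}\quad\text{for some }\kappa\in\mathbb C^\times,\tag{2.3}$$
$$\mathrm{At}(\mathcal F)=c^2\circ(\mu\otimes\mathrm{id}).\tag{2.4}$$
Here $\mu:T[-1]\to E\otimes E$ is induced by the moment map $\check{\mathfrak g}\to\mathrm{Sym}^2\check M$ and the Gysin map of the diagonal of $C$. In particular $\mathrm{sw}\circ\mu=-\mu$. (The swap in [CW] is that of $E[1]\otimes E[1]$, so it has the opposite sign.)

After rescaling, $c$ defines the canonical action of $\mathrm{Cl}(E)$ over $\mathrm{Loc}^\circ$.

## 3. Finiteness

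**Lemma 3.1.** *Let $L$ be reductive, and let $f:\mathcal Y\to\mathrm{Bun}_L$ be representable with $\mathcal Y$ of finite type. Then $\Psi\mathbb L_L(f_!\mathbb C)$ is bounded with coherent cohomology.*

*Proof.* We argue as in [CW, §2.1]. Write $f_!\mathbb C=j_!K$, where $j$ is the inclusion of a quasi-compact co-truncative open substack [DG2] and $K$ is bounded holonomic. The functor $j_!$ preserves compactness and has bounded amplitude [GLC, I, §2.2]. So (I3) gives boundedness.

For every $N$ there is a map $K_N\to K$, with $K_N$ compact, whose cone lies in degrees $\le-N$ [DG1, §9.4]. The object $\mathbb L_Lj_!K_N$ is compact, hence coherent. By (I3), it computes any given cohomology sheaf of $\Psi\mathbb L_Lj_!K$ once $N$ is large. ∎

**Proposition 3.2.** *On all of $\mathrm{Loc}_{\check G}$, the complex $\Psi\mathcal F$ is bounded below with coherent cohomology.*

*Proof.* For a Harder–Narasimhan type $\lambda$ of $H$-bundles, let $K_\lambda$ be the $!$-pushforward to $\mathrm{Bun}_G$ of the constant sheaf on its stratum. Enumerate the strata so that every initial union is open. Then $P$ is the colimit of a sequence with successive cones $K_\lambda$. By Lemma 3.1, it suffices to show that for every $N$,
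$$\Psi\mathbb L_GK_\lambda\in\mathrm{QCoh}^{\ge N}\quad\text{for all but finitely many }\lambda.\tag{3.1}$$

Put $r=\lfloor(n-1)/2\rfloor$. Let $a_1\ge\dots\ge a_r\ge0$ be the first $r$ slopes, with multiplicity, of an orthogonal bundle $\mathcal W$ of type $\lambda$. Put $a_{r+1}=0$. Keep those steps of the Harder–Narasimhan filtration whose rank $j\le r$ satisfies $a_j-a_{j+1}>2g-2$. We discard the finitely many $\lambda$ with no such step.

These steps form an isotropic flag. Call its largest member $\mathcal E$ and its graded pieces $\mathcal G_1,\dots,\mathcal G_s$. The flag defines reductions of $\mathcal W$ and of $\mathcal V=\mathcal W\oplus\mathcal O$ to parabolics $Q_W,Q_V$, with Levis $L_W,L_V$. Put $Q=Q_V\times Q_W$ and $L=L_V\times L_W$.

Let $\mathcal M_\lambda\subset\mathrm{Bun}_{L_W}$ be the stratum of type $\lambda$. Its preimage in $\mathrm{Bun}_{Q_W}$ is the $\lambda$-stratum of $\mathrm{Bun}_H$. Let $K'_\lambda$ be the $!$-pushforward of the constant sheaf along $\mathcal M_\lambda\to\mathrm{Bun}_L$.

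The bundle associated with the nilradical of $Q_W$ has graded pieces
$$\mathcal G_i\otimes\mathcal G_{i'}\ \text{ and }\ \mathcal G_i\otimes\mathcal G_{i'}^\vee\ \ (i<i'),\qquad \wedge^2\mathcal G_i,\qquad\mathcal G_i\otimes(\mathcal E^\perp/\mathcal E),$$
where $\perp$ is taken in $\mathcal W$. For $Q_V$ there are in addition the pieces $\mathcal G_i$. All slopes of all these bundles exceed $2g-2$, so their $H^1$ vanishes.

Hence, over $\mathcal M_\lambda$, the stacks $\mathrm{Bun}_{Q_W}$ and $\mathrm{Bun}_{Q_V}$ are the classifying stacks of smooth unipotent group schemes $N_W\subset N_V$. Their relative dimensions satisfy $h_V-h_W=\chi(\mathcal E)$.

The map $BN_W\to B(N_V\times N_W)$ is a fibration in affine spaces of dimension $h_V$. Thus $K_\lambda\cong p_!q^*K'_\lambda[-2h_V]$. Since $\dim q=-h_V-h_W$, we obtain
$$K_\lambda\cong\mathrm{Eis}_Q(K'_\lambda)[-\chi(\mathcal E)].\tag{3.2}$$

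Consecutive slopes within each $\mathcal G_i$ differ by at most $2g-2$, and the slopes of $\mathcal E^\perp/\mathcal E$ are bounded. So there are only finitely many $\mathcal M_\lambda$ up to twisting the $\mathcal G_i$ by line bundles. By (I2) and Lemma 3.1, the objects $\Psi\mathbb L_LK'_\lambda$ are uniformly bounded below. By (2.1), so are the objects $\Psi\mathbb L_G\mathrm{Eis}_Q(K'_\lambda)$.

Finally, $\chi(\mathcal E)\ge a_1-r(g-1)$, and only finitely many $\lambda$ have $a_1$ below a given bound. So (3.2) implies (3.1). ∎

## 4. Local freeness and weights

**Proposition 4.1.** *The restriction $\mathcal F|_{\mathrm{Loc}^\circ}$ lies in $\mathrm{QCoh}$. Smooth-locally, it is a direct sum $\bigoplus_{i\ge i_0}\mathcal S_i[-i]$, where the $\mathcal S_i$ are vector bundles of finite rank.*

*Proof.* Let $f:U\to\mathrm{Loc}^\circ$ be smooth, with $U$ affine and connected, and put $\mathcal K=f^!\mathcal F$. By (2.4), $\mathrm{At}(\mathcal K)$ factors through a map $T_U[-1]\to f^*E^{\otimes2}$, tensored with $\mathcal K$. That map is an element of
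$$H^1(U,T_U^\vee\otimes f^*E^{\otimes2}).$$
This group vanishes, because $T_U^\vee$ lies in degrees $\le0$ and $f^*E$ is a vector bundle. Hence $\mathrm{At}(\mathcal K)=0$, and $\mathcal K\in\mathrm{QCoh}(U)$.

By Proposition 3.2, there is an integer $a$ such that $\mathcal K\to\mathcal K^+:=\tau^{\ge a}\mathcal K$ becomes an isomorphism under $\Psi$. Here the truncation is taken in $\mathrm{IndCoh}$. By naturality, $\Psi(\mathrm{At}(\mathcal K^+))=0$. The source and target of $\mathrm{At}(\mathcal K^+)$ are bounded below, so $\mathrm{At}(\mathcal K^+)=0$.

Let $\gamma$ be a map from a smooth affine curve to $U$. Then $\gamma^!\mathcal K^+$ has coherent cohomology and zero Atiyah class. Its cohomology sheaves therefore admit connections, so they are locally free. Any two closed points of $U$ are joined by a chain of such curves. Hence each number $\dim H^j(i_x^!\mathcal K^+)$ is independent of $x\in U(\mathbb C)$.

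The Grothendieck dual $\mathbb D\Psi\mathcal K$ is bounded above with coherent cohomology. Its derived fibre at $x$ is dual to $i_x^!\mathcal K^+$. So its top cohomology sheaf has constant fibre dimension. As $U$ is reduced and affine, this sheaf is projective and splits off. Repeating the argument shows that $\mathbb D\Psi\mathcal K$ is a direct sum of shifted vector bundles. Since $U$ is Gorenstein by (I1), biduality gives the assertion. ∎

For $\sigma\in\mathrm{Loc}^\circ(\mathbb C)$, let $S_\sigma$ be the irreducible module of the matrix algebra $\mathrm{Cl}(E_\sigma)$. It has dimension $2^{(g-1)\dim\check M}$. By (2.3),
$$H^*(\mathcal F_\sigma)=S_\sigma\otimes\Lambda_\sigma$$
for a graded vector space $\Lambda_\sigma$. By Proposition 4.1, its graded dimension is locally constant in $\sigma$. We will prove that $\dim\Lambda_\sigma=1$.

**Lemma 4.2.** *Suppose that $\mathbb G_m\to\mathrm{Aut}(\sigma)$ acts on $E_\sigma=E_-\oplus E_0\oplus E_+$ with weights $-1,0,1$. Let $S_0\subset S_\sigma$ be the annihilator of $E_+$, which is the irreducible $\mathrm{Cl}(E_0)$-module. Then*
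$$H^*(\mathcal F_\sigma)=\bigoplus_i\wedge^iE_-\otimes S_0\otimes\Lambda_\sigma,$$
*and the $i$-th summand has weight $\frac12\dim E_+-i$.*

*Proof.* The decomposition is the usual model of the spin module. For the weights, we may assume $\Lambda_\sigma\ne0$.

Pull (2.4) back to $B\mathbb G_m$. It shows that the generator of $\mathrm{Lie}\,\mathbb G_m$ acts as $a\otimes1$, where $a\in\mathrm{Cl}(E_\sigma)$ is the image of an antisymmetric tensor. So $a$ is a sum of commutators and has trace zero on $S_\sigma$.

Since $c$ is equivariant, $[a,x]=jx$ for $x\in E_\sigma$ of weight $j$. Therefore $a$ preserves $S_0$ and commutes with $\mathrm{Cl}(E_0)$. It acts on $S_0$ by a scalar $w$, and on $\wedge^iE_-\otimes S_0$ by $w-i$. The trace condition gives $w=\frac12\dim E_+$. ∎

## 5. Constant terms of the period sheaf

We use two kinds of parabolic $Q\subset G$. Each has Levi of the form $L=\mathrm{GL}_k\times G_0$, and comes with a period sheaf $P_0$ for $G_0$ and an integer $d_0$.

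- **Case A.** Here $n$ is odd, and $Q$ stabilizes an isotropic line in $\mathbb C^n$. We have $k=1$, $G_0=G_{n-1,n-2}$, $P_0=P_{n-1,n-2}$ and $d_0=0$.
- **Case B.** Here $k\ge1$, $m=n-1-2k\ge1$, and $Q$ stabilizes an isotropic $k$-plane in $\mathbb C^{n-1}$. We have $G_0=G_{n,m}$, $P_0=P_{n,m}$ and $d_0=k(k+1)(g-1)$.

In both cases one factor $G''$ of $G$ is left unchanged. For a $\check G_0$-local system $\sigma_0$, let $\sigma''$ be the standard local system belonging to that factor, and $\sigma'$ the other one. Both are self-dual.

Let $J$ be the smooth $2g$-dimensional variety of rank one local systems trivialized at a point. Put $B=J^k\times\mathrm{Loc}^\circ_{\check G_0}$. Let $B'\subset B$ consist of the points $(\eta_1,\dots,\eta_k,\sigma_0)$ such that:

- $\eta_i\otimes\eta_j$ is nontrivial for all $i,j$;
- no $\eta_i$ is a Jordan–Hölder constituent of $\sigma'$ or $\sigma''$.

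This substack is open. Indeed, $\eta$ is a constituent of $\sigma$ exactly when it maps nontrivially to a quotient of $\sigma$, and the quotients form a proper family. The complement of $B'$ has codimension at least $2g$ in every fibre $J^k$. In particular, $\mathrm{pr}:B'\to\mathrm{Loc}^\circ_{\check G_0}$ is smooth and surjective.

Define $u:B'\to\mathrm{Loc}_{\check L}$ by $(\eta,\sigma_0)\mapsto(\tau,\sigma_0)$, where $\tau=\bigoplus\eta_i$. Put $\Phi=u^!\mathbb L_L$. This functor preserves colimits. Let $\mathrm{CT}^d$ be the part of $\mathrm{CT}_Q(P)$ on which the $\mathrm{GL}_k$-bundle has degree $d$.

**Proposition 5.1.** *Up to a graded line bundle, $\Phi(\mathrm{CT}^{d_0})\cong\mathrm{pr}^!\,\mathbb L_{G_0}P_0$. In Case B, moreover, $\Phi(\mathrm{CT}^d)=0$ for $d>d_0$.*

We first prove two lemmas.

**Lemma 5.2.** *Let $1\le j\le k$. Let $R\subset L$ stabilize a $j$-plane for $\mathrm{GL}_k$ and an isotropic $j$-plane for $G''$. Write its Levi as $\mathrm{GL}_j\times\mathrm{GL}_j\times L'$, and let $\Delta$ be the diagonal of $\mathrm{Bun}_{\mathrm{GL}_j}$. Then*
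$$\Phi\,\mathrm{Eis}_R(\Delta_!\mathbb C\boxtimes K')=0\quad\text{for every }K'\in\mathrm{Dmod}(\mathrm{Bun}_{L'}).$$

*Proof.* Apply to $\Delta_!\mathbb C$ either the Hecke functor of the standard representation in the first variable, or that of its dual in the second. Both give the pushforward of the same shifted constant sheaf on the stack of elementary modifications. Hence $\mathcal K=\mathbb L(\Delta_!\mathbb C)$ admits an isomorphism of D-modules along $C$,
$$\alpha:\tau_1\otimes\mathcal K\xrightarrow{\sim}\tau_2^\vee\otimes\mathcal K,$$
where $\tau_1,\tau_2$ are the universal local systems.

Put $\mathcal T=\mathcal Hom(\tau_1,\tau_2^\vee)$. By adjunction, $\alpha$ is a map $\mathcal K\to R\Gamma_{\mathrm{dR}}(C,\mathcal T)\otimes\mathcal K$. Its fibre $\alpha_x$ at $x\in C$ is obtained by composing with the evaluation $R\Gamma_{\mathrm{dR}}(C,\mathcal T)\to\mathcal T_x$.

On the open set where $\mathrm{Hom}(\tau_1,\tau_2^\vee)=0$, the source of the evaluation is perfect of Tor amplitude $[1,2]$. Its target is a vector bundle in degree $0$. So the evaluation is zero on every affine chart of this open set. There $\alpha_x$ is both zero and invertible, and therefore $\mathcal K=0$.

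By (2.1) and properness of $\check p$, the transform of $\mathrm{Eis}_R(\Delta_!\mathbb C\boxtimes K')$ is supported on the following closed set: $\tau$ has a subquotient $\tau_1$, and $\sigma''$ has a subquotient $\tau_2$, with $\mathrm{Hom}(\tau_1,\tau_2^\vee)\ne0$. At such a point, $\tau$ and $\sigma''$ share a constituent. So this set does not meet $u(B')$. ∎

The conclusion also holds for each summand obtained by fixing degrees. Shifts depending on those degrees therefore do not affect it.

The next lemma is the standard Fourier expansion of a delta sheaf.

**Lemma 5.3.** *Let $\mathcal N$ be a vector bundle of constant rank and degree on $\mathcal Y\times C$, and let $\mathcal T$ be an $\mathcal N$-torsor. Let $z:\mathcal Z\to\mathcal Y$ classify trivializations of $\mathcal T_y$. Let $z':\mathcal Y^\vee\to\mathcal Y$ classify maps $\xi:\mathcal N_y\to\Omega$. Then*
$$z_!\mathbb C\cong z'_!\exp\langle\xi,[\mathcal T]\rangle\,[-2\chi(\mathcal N_y)].$$

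*Proof.* By base change, we may take $\mathcal Y$ to be the stack of all pairs $(\mathcal N,\mathcal T)$. Over a quasi-compact open substack $U$ of the stack of bundles, represent $R\Gamma(C,\mathcal N)$ by a map of vector bundles $\delta:N^0\to N^1$. Then $\mathcal Y|_U=[N^1/N^0]$, and $\xi$ ranges over $\ker\delta^\vee$.

Push $\exp\langle\xi,v\rangle$ forward along $N^1\times_U(N^1)^\vee\to[N^1/N^0]$. Integrating first over $\xi$ gives $z_!\mathbb C[-2\,\mathrm{rk}\,N^1]$. Integrating first along the $N^0$-orbits gives $z'_!\exp\langle\xi,[\mathcal T]\rangle[-2\,\mathrm{rk}\,N^0]$. This proves the claim over $U$.

Now take an exhausting sequence of such $U$. The sets of isomorphisms over them form an inverse system of torsors under linear algebraic groups, with algebraic transition maps. This system satisfies the Mittag-Leffler condition. Its limit is therefore nonempty, which gives a global isomorphism. ∎

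### Proof of Proposition 5.1 in Case A

By base change, $\mathrm{CT}^0$ is, up to shift, the pushforward of the constant sheaf on the stack of pairs $(\mathcal W,\mathcal L)$. Here $\mathcal W$ is an $H$-bundle and $\mathcal L\subset\mathcal W\oplus\mathcal O$ is an isotropic line subbundle of degree $0$. The projection $\mathcal L\to\mathcal O$ is either zero or an isomorphism.

On the closed locus where it is zero, $\mathcal L\subset\mathcal W$. This locus contributes a shifted summand of $\mathrm{Eis}_R(\Delta_!\mathbb C\boxtimes P_{n-2,n-3})$, with $j=1$. By Lemma 5.2, $\Phi$ kills it.

On the open locus, $\mathcal L$ is spanned by $(w,1)$ for a section $w$ of $\mathcal W$ of norm $-1$, and $\mathcal L^\perp/\mathcal L\cong w^\perp$. So this locus is $\mathrm{Bun}_{\mathrm{SO}_{n-2}}$. It contributes $(\mathrm{pt}\to\mathrm{Bun}_{\mathrm{GL}_1})_!\mathbb C\boxtimes P_0$. The first factor is the Whittaker sheaf of $\mathrm{GL}_1$, so (I2) finishes the proof. ∎

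### Proof of Proposition 5.1 in Case B

For $0\le j\le k$, let $\mathcal Y_j$ classify the following data, where $\mathcal E_i$ and $\mathcal E'_i$ have rank $i$:

- an $\mathrm{SO}_n$-bundle $\mathcal V$ with an isotropic flag $\mathcal E_j\subset\dots\subset\mathcal E_k$;
- an $\mathrm{SO}_m$-bundle $\mathcal W_0$ and an isomorphism $\mathcal E_k^\perp/\mathcal E_k\cong\mathcal W_0\oplus\mathcal O$;
- a flag of vector bundles $\mathcal E'_j\subset\dots\subset\mathcal E'_k$;
- isomorphisms $\mathcal E_j\cong\mathcal E'_j$ and $\mathcal L_i:=\mathcal E_i/\mathcal E_{i-1}\cong\mathcal E'_i/\mathcal E'_{i-1}$ for $j<i\le k$;
- nonzero maps $\xi_i:\mathcal L_i\to\mathcal L_{i+1}\otimes\Omega$ for $j<i\le k$, where $\mathcal L_{k+1}=\mathcal O$.

Define $\mathcal E_{k+1}$ as in §1.1, and put $\mathcal E'_{k+1}=\mathcal E'_k\oplus\mathcal O$. Let $e_i,e'_i\in\mathrm{Ext}^1(\mathcal L_{i+1},\mathcal L_i)$ be the extension classes of the two flags, and put
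$$f_j=\sum_{j<i\le k}\langle\xi_i,e_i-e'_i\rangle.$$
Map $\mathcal Y_j$ to $\mathrm{Bun}_L$ by $(\mathcal E'_k,\mathcal V,\mathcal W_0)$.

Let $\mathcal Z_j\to\mathcal Y_j$ classify isomorphisms $\mathcal E_{j+1}\cong\mathcal E'_{j+1}$ of extensions of $\mathcal L_{j+1}$ by $\mathcal E_j$. These are the trivializations of a torsor under $\mathcal Hom(\mathcal L_{j+1},\mathcal E_j)$.

A *piece* of $\mathcal Z_j$ is the open and closed substack obtained by fixing the degrees of $\mathcal E_j,\mathcal L_{j+1},\dots,\mathcal L_k$. Their sum is its *total degree*. For a piece $\mathcal Z$, let $[\mathcal Z]$ be the $!$-pushforward of $\exp(f_j)$ to $\mathrm{Bun}_L$.

**The first stack.** A point of $\mathcal Z_k$ lifts the unit section of $\mathcal O$ to a section $v$ of $\mathcal E_k^\perp$, necessarily of norm $1$. Taking $\mathcal W=v^\perp$ identifies $\mathcal Z_k$ with the stack of $H$-bundles with an isotropic subbundle of rank $k$. By base change, $\mathrm{CT}^d$ is a shift of $[\mathcal Z]$ for the piece $\mathcal Z\subset\mathcal Z_k$ of degree $d$.

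**The inductive step.** Let $j\ge1$, and let $\mathcal Z$ be a piece of $\mathcal Z_j$. By Lemma 5.3, $[\mathcal Z]$ is a shift of the pushforward of
$$\exp\big(f_j+\langle\xi,[\mathcal E_{j+1}]-[\mathcal E'_{j+1}]\rangle\big).$$
This sheaf lives on the stack of points of $\mathcal Y_j$, of the given degrees, together with a map $\xi:\mathcal E_j\to\mathcal L_{j+1}\otimes\Omega$.

Consider the closed locus $\xi=0$. The subbundles $\mathcal E'_j$ and $\mathcal E_j$ give a reduction to the parabolic $R$ of Lemma 5.2. Apart from the isomorphism $\mathcal E_j\cong\mathcal E'_j$, all remaining data, and the function $f_j$, involve only $\mathcal E'_k/\mathcal E'_j$, $\mathcal E_j^\perp/\mathcal E_j$ and $\mathcal W_0$. So this locus contributes a shifted summand of some $\mathrm{Eis}_R(\Delta_!\mathbb C\boxtimes K')$, which $\Phi$ kills.

Stratify the locus $\xi\ne0$ by the number of zeros of $\xi$. The loci with at most a given number of zeros are open and exhaust it. On each stratum, put $\mathcal E_{j-1}=\ker\xi$ and let $\xi_j$ be the induced map on $\mathcal L_j$. This identifies the strata with the pieces $\mathcal Z'$ of $\mathcal Z_{j-1}$ whose degrees refine those of $\mathcal Z$. The function becomes $f_{j-1}$.

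Therefore a shift of $\Phi[\mathcal Z]$ has an exhaustive increasing filtration whose graded pieces are these $\Phi[\mathcal Z']$, each occurring once.

**The last stack.** On $\mathcal Z_0=\mathcal Y_0$, the nonzero maps $\xi_i$ force $\deg\mathcal L_i\le(k+1-i)(2g-2)$. So every nonempty piece has total degree at most $d_0$. Exactly one, say $\mathcal Z^{\max}$, has total degree $d_0$. The filtrations above now give $\Phi(\mathrm{CT}^d)=0$ for $d>d_0$, and identify $\Phi(\mathrm{CT}^{d_0})$ with a shift of $\Phi[\mathcal Z^{\max}]$.

On $\mathcal Z^{\max}$ all the $\xi_i$ are isomorphisms, and they identify $\mathcal L_i$ with $\Omega^{k+1-i}$. Thus $\mathcal Z^{\max}$ is the product of $\mathcal B_{n,m}$ and the stack of flags $\mathcal E'_\bullet$ with these graded pieces. Moreover, $f_0=\sum_{i\le k}e_i-\sum_{i<k}e'_i$.

So $[\mathcal Z^{\max}]$ is the external product of $P_{n,m}$ and a central translate of the Whittaker sheaf of $\mathrm{GL}_k$. Again (I2) finishes the proof. ∎

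## 6. Proof of the theorem for $m=n-1$

### 6.1. The spectral constant term

Keep the notation of §5, in either case. Let $\check Q$ be the parabolic in (2.2), with nilradical $\check{\mathfrak n}$. Identify the centre of $\mathrm{GL}_k\subset\check L$ with $\mathbb G_m$ so that its weights on $\check{\mathfrak n}$ are positive. Put
$$A=B'\times_{\mathrm{Loc}_{\check L}}\mathrm{Loc}_{\check Q}.$$

Up to replacing $\tau$ by its dual, the weight spaces of $\check{\mathfrak n}$ give the local systems $\tau\otimes\sigma'$ and either $\mathrm{Sym}^2\tau$ or $\wedge^2\tau$. On $B'$, these have $H^0=H^2=0$. Hence $A\to B'$ is an iterated torsor under vector bundles. The group $\mathbb G_m$ contracts it to the section given by $\check L\subset\check Q$.

For $b\in B'(\mathbb C)$, this section gives the induced $\check G$-local system $\sigma$, with
$$\check M_\sigma=(\tau\oplus\sigma'\oplus\tau^\vee)\otimes\sigma''.$$
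This local system has no invariants. At any other point of the fibre $A_b$, the local system $\check M$ has a filtration with associated graded $\check M_\sigma$. So $A$ maps into $\mathrm{Loc}^\circ$. Lemma 4.2 applies to $\sigma$, with $E_0=H^1(C,\sigma'\otimes\sigma'')$.

By Proposition 4.1, the cohomology sheaves of $\mathcal F|_{A_b}$ are equivariant vector bundles. As the action is contracting, each is equivariantly isomorphic to $\mathcal O$ tensored with its fibre at the origin. Base change in (2.2) therefore gives an isomorphism of graded $\mathbb G_m$-representations
$$\ell_b\otimes\bigoplus_dH^*\big(\Phi(\mathrm{CT}^d)_b\big)\cong H^*(\mathcal F_\sigma)\otimes\mathcal O(A_b)\otimes\det(T_0^\vee A_b)[\dim A_b].\tag{6.1}$$
By (I2), the summands on the left are the weight spaces.

By Lemma 4.2, every weight space on the right is a direct sum of copies of $S_0\otimes\Lambda_\sigma[\dim A_b]$. Taking $d=d_0$ and using Proposition 5.1, we conclude:

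> $(*)$ Up to a shift independent of $b$, the cohomology of the fibre of $\mathbb L_{G_0}P_0$ at $\sigma_0$ is a direct sum of copies of $S_0\otimes\Lambda_\sigma$.

### 6.2. Multiplicity one

By (I1), $\mathrm{Loc}_{\check G}$ has two components. Both are irreducible, and they are distinguished by the orthogonal factor of $\check G$. So the graded dimension of $\Lambda_\sigma$ is constant on the part of $\mathrm{Loc}^\circ$ in each component.

*Suppose $n$ is even.* Use Case B with $m=1$. Then $P_0$ is the Whittaker sheaf, and $\sigma_0$ is an arbitrary $\mathrm{SO}_n$-local system. Thus $\sigma$ can be chosen in either component. The fibre of $\mathbb L_{G_0}P_0$ is one-dimensional, in a fixed degree. By $(*)$, the same holds for $\Lambda_\sigma$.

*Suppose $n$ is odd.* Use Case A. The orthogonal factors of $\check G$ and $\check G_0$ agree. By the even case, $\mathrm{Loc}^\circ_{\check G_0}$ meets both components, so $\sigma$ can again be chosen in either component. The even case also shows that the fibre of $\mathbb L_{G_0}P_0$ has dimension $\dim S_0$ and lies in a fixed degree. By $(*)$, $\Lambda_\sigma$ is one-dimensional, in a fixed degree.

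Proposition 4.1 now shows that $\mathcal F|_{\mathrm{Loc}^\circ}$ is a shift of a vector bundle $\mathcal S$ with fibres $S_\sigma$. The action map $\mathrm{Cl}(E)\to\mathcal End(\mathcal S)$ is an isomorphism on every fibre, hence an isomorphism. The embedding $\mathrm{QCoh}\subset\mathrm{IndCoh}$ is fully faithful and $\mathrm{QCoh}$-linear, so $\mathcal End(\mathcal S)=\underline{\mathrm{End}}(\mathcal F|_{\mathrm{Loc}^\circ})$. This proves (1) and (2) for $m=n-1$.

### 6.3. Maximality

Suppose $\mathcal F$ is perfect near a closed point $\sigma\notin\mathrm{Loc}^\circ$. By Poincaré duality, choose $x\in H^{-1}(E_\sigma)$ and $y\in H^1(E_\sigma)$ with $\langle x,y\rangle\ne0$. By (2.3), $c(x)c(y)-c(y)c(x)$ is a nonzero scalar on the finite-dimensional space $H^*(\mathcal F_\sigma)$.

Taking the ordinary trace gives $\mathcal F_\sigma=0$. So $\mathcal F$ vanishes near $\sigma$. This is impossible, because §6.2 shows that $\mathrm{Loc}^\circ$ is dense and that $\mathcal F$ has positive rank there. This proves (3). ∎

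## 7. Proof of the theorem for $m<n-1$

Use Case B with $k=(n-1-m)/2$. The calculation in Step 1 is valid for all $m\ge1$.

**Step 1: the top weight in (6.1) occurs at $d=d_0$.** Let $\nu>0$ be the weight of $\det\check{\mathfrak n}$, and put $\check n=\mathrm{rk}\,\sigma''$. From the description of $\check{\mathfrak n}$ in §6.1:

- if $m$ is odd, then $\check n=m+2k+1$ and $\nu=k(m-1)+k(k+1)$;
- if $m$ is even, then $\check n=m+2k$ and $\nu=km+k(k-1)$.

In both cases,
$$k\check n-\nu=k(k+1).\tag{7.1}$$

We have $\frac12\dim E_+=(g-1)k\check n$. The line $\det T_0^\vee A_b$ has weight $-(2g-2)\nu$. By Lemma 4.2 and §6.2, the right side of (6.1) therefore has top weight $(g-1)(k\check n-2\nu)$. Its weights are unbounded below.

The $d$-th summand on the left has weight $\pm d+\varepsilon(g-1)\nu$, and it vanishes for $d>d_0$. So the sign in front of $d$ is $+$. By (7.1), the largest $d$ with a nonzero summand is
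$$d_0-(1+\varepsilon)(g-1)\nu.$$

For $m=1$, the $d_0$-summand is nonzero by Proposition 5.1 and (I2). Hence $\varepsilon=-1$. Since $\varepsilon$ is independent of the group and the parabolic, the top weight occurs at $d=d_0$ for every $n$ and $m$.

**Step 2: the isomorphism over $B'$.** Pull $\mathcal S$ back along the section $B'\to A$, and let $\mathcal S^{\mathrm{top}}$ be its summand of top weight $(g-1)k\check n$.

Let $E_{n,m}$ be the quadratic bundle of §1.1 for $G_{n,m}$. The weight zero summand of the pullback of $E$ is $\mathrm{pr}^*E_{n,m}$. So the Clifford action on $\mathcal S$ induces an algebra map
$$\mathrm{pr}^*\mathrm{Cl}(E_{n,m})\to\mathcal End(\mathcal S^{\mathrm{top}}).$$
By Lemma 4.2, the fibres of $\mathcal S^{\mathrm{top}}$ are the irreducible modules $S_0$. So this map is an isomorphism.

Locally on $B'$, an equivariant vector bundle on $A$ is the pullback of its restriction to the section. The pushforward of $\mathcal O_A$ has weights $\le0$, with weight zero part $\mathcal O_{B'}$. Hence restriction to the section identifies the top weight part of $u^!\check q_*\check p^!\mathcal F$ with $\mathcal S^{\mathrm{top}}$, up to a graded line bundle.

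By (2.2), Step 1 and Proposition 5.1, it follows that $\mathrm{pr}^!\mathcal F_{n,m}\cong\mathcal S^{\mathrm{top}}$ up to a graded line bundle. As $\mathrm{pr}$ is smooth and surjective, $\mathcal F_{n,m}|_{\mathrm{Loc}^\circ_{\check G_0}}$ is a shift of a vector bundle $\mathcal S_{n,m}$ of the asserted rank. We also obtain an isomorphism of algebras on $B'$:
$$\mathrm{pr}^*\mathrm{Cl}(E_{n,m})\cong\mathrm{pr}^*\mathcal End(\mathcal S_{n,m}).\tag{7.2}$$

**Step 3: extension to $B$.** Let $\jmath:B'\to B$ be the inclusion. Its complement has codimension at least $2g\ge4$.

If $m\ge3$, then $B$ is classical and Cohen–Macaulay by (I1). If $m=2$, the factor $\mathrm{Loc}_{\mathbb G_m}$ makes $B$ the product of a classical Cohen–Macaulay stack and $\mathrm{pt}\times_{\mathbb A^1}\mathrm{pt}$. In either case, the local cohomology of $\mathcal O_B$ along the complement vanishes in degrees $\le2$. Thus, for every vector bundle $\mathcal A$ on $B$,
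$$\mathcal A\xrightarrow{\sim}\tau^{\le0}\jmath_*\jmath^*\mathcal A.$$

The functor $\tau^{\le0}\jmath_*$ is lax monoidal. So (7.2) extends to an isomorphism of algebras over $B=J^k\times\mathrm{Loc}^\circ_{\check G_0}$. Restricting to the identity element of $J^k$ gives
$$\mathrm{Cl}(E_{n,m})\cong\mathcal End(\mathcal S_{n,m}),$$
which is (1.1). ∎
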